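\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dS}{\mathbb{S}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bd}{\bar\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{\bf Cyclic Steiner Structures in Dimensions\\ Independent of the Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A Steiner structure $\dS_q[2,k,n]$ is a family of $k$-dimensional subspaces of
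$\F_{q^n}$ which covers every two-dimensional subspace once. It is cyclic if it
is invariant under multiplication by the nonzero elements of the field. We prove
that there is an absolute constant $c_0$ with the following property. For every
prime power $q$, every $k\ge3$, and every composite $n\ge k^{c_0}$, a cyclic
$\dS_q[2,k,n]$ exists if and only if $n\equiv1$ or $k \pmod{k(k-1)}$. The bound
on $n$ is polynomial in $k$ and does not involve $q$. The proof starts from an
algebraic cyclic packing which is almost perfect, and completes it by trades.
Prime dimensions are not covered.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\cG_q(n,k)$ denote the Grassmannian of $k$-dimensional subspaces of
$\F_q^n$. Its subsets serve as error-correcting codes in network
coding~\cite{KoKs}. A subset of $\cG_q(n,k)$ is a \emph{Steiner structure}
$\dS_q[t,k,n]$ if every $t$-dimensional subspace lies in precisely one of its
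members. Identify $\F_q^n$ with $\F_{q^n}$. Multiplication by a nonzero field
element is called a \emph{cyclic shift}, and a Steiner structure is
\emph{cyclic} if it is invariant under all cyclic shifts.

Etzion and Vardy~\cite{EtVa12} found, by computer search, a cyclic
$\dS_2[2,3,13]$ which is also invariant under the Frobenius map; see
also~\cite{BEOVW}. Keevash, Sah, and Sawhney~\cite{KSS} proved that for fixed
$q$, $t$, and $k$, the divisibility conditions suffice for the existence of an
$\dS_q[t,k,n]$ when $n$ is large. It was shown recently~\cite{qSTS} that an
$\dS_q[2,3,n]$ exists for all $n\equiv1,3\pmod 6$ with $n\ge10(q^2+q+1)$. In
both theorems the bound on $n$ depends on $q$, and neither prescribes
automorphisms. Cyclic structures were studied by Buratti, Naki\'c, and
Wassermann~\cite{BNW}, who showed that an $\dS_q[2,k,n]$ can exist only if
$n\equiv1$ or $k\pmod{k(k-1)}$. We call such $n$ \emph{admissible}.

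Our main result, Theorem~\ref{thm:main}, is that \emph{a cyclic $\dS_q[2,k,n]$
exists, over every finite field, for every admissible composite
$n\ge k^{c_0}$}, where $c_0$ is an absolute constant. This includes all
$n\equiv k\pmod{k(k-1)}$ beyond the bound, and all admissible $n$ outside a set
of density zero. We do not treat prime $n$, and we do not compute $c_0$.

The proof follows the absorption scheme of Keevash~\cite{Kee14} and
of~\cite{KSS}, from which we take the ideas of a template, a signed
decomposition, and the splitting and elimination of signed blocks. We do not
use their random greedy covering, since for fixed $n$ the number of
two-dimensional subspaces in a block grows with $q$. Our template is almost
perfect from the outset. It is built from the rank-metric codes of
Delsarte~\cite{Del78} and Gabidulin~\cite{Gab85}, and from subspaces of the
kind used for cyclic codes in~\cite{RRT}. Distributing blocks over the fibers
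of a linear projection goes back to Wilson~\cite{Wil74}. For $k=3$, the trade
in Section~\ref{sec:cyclic} is the one between the two families of planes on
the Klein quadric; compare~\cite{HKK}.

Section~\ref{sec:trades} collects the trades that we need. In
Section~\ref{sec:flex} we construct almost perfect packings which can be
rearranged to contain a typical block. Section~\ref{sec:orbits} deals with the
orbits of the cyclic shifts, and Section~\ref{sec:cyclic} proves the main
result. Section~\ref{sec:prime} discusses prime dimensions,
Section~\ref{sec:related} lists some consequences, and
Section~\ref{sec:conclude} concludes.

\section{Trades in the Grassmannian}
\label{sec:trades}

Fix a prime power $q$ and an integer $k\ge3$. Spaces and maps are linear over
$\F_q$ unless another field is named. \emph{Points}, \emph{lines}, and
\emph{blocks} are subspaces of dimension $1$, $2$, and $k$. Put
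$[j]=(q^j-1)/(q-1)$. A block has $r=[k][k-1]/[2]$ lines. A \emph{packing} is a
set of blocks no two of which share a line.

The letter $\Theta$ denotes a positive number which is at most $q^{k^c}$ for
some absolute constant $c$. Its value may change from one occurrence to the
next, but it depends only on $q$ and $k$.

We identify a multiset with the sum of its members. For an integer combination
$\Phi$ of blocks, $\partial\Phi$ is obtained by replacing each block with the
sum of its lines, and $|\Phi|$ is the sum of the absolute values of the
coefficients. For multisets of blocks, write $\cA\preceq\cB$ if
$\partial\cB=\partial\cA+\partial\Psi$ for some multiset $\Psi$ of blocks. This
relation is transitive and additive.

A map $P\to W$ is identified with its graph in $P\oplus W$. Thus the lines of
$P\oplus W$ which meet $W$ trivially are the maps $\ell\to W$, where $\ell$ is a
line of $P$. We often use the fact that the Moore matrix $(x_i^{q^j})$ of
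$\F_q$-independent field elements is nonsingular. Its $2\times2$ case gives the
following well-known lemma.

\begin{lemma}
\label{lem:mrd}
Let $W$ be a vector space over a finite extension $K$ of $\F_q$, let
$\pi:P\to K$ be injective, and let $\ell$ be a line of $P$. Every map
$\ell\to W$ is the restriction of exactly one map $a\pi+b\pi^q$ with
$a,b\in W$. The $K$-span of its image is $Ka+Kb$.
\end{lemma}

Let $\dim E=2k$ and let $Y$ be a block of $E$. A \emph{tiling} of $(E,Y)$ is a
packing by complements of $Y$ which covers all lines that meet $Y$ trivially.
By Lemma~\ref{lem:mrd}, every complement of $Y$ belongs to a tiling. In
particular, if $\pi:B\to K=\F_{q^k}$ is bijective, then
\begin{equation}
\label{eq:split}
\{\alpha\pi+\beta\pi^q:\alpha,\beta\in K\}\quad\text{and}\quad
\{\alpha\pi+\beta\pi^q+\pi^{q^2}:\alpha,\beta\in K\}
\end{equation}
are tilings of $(B\oplus K,K)$. The first contains $B$. Each member of the
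second meets $B$ in at most a line.

\begin{lemma}
\label{lem:clean}
Let $\Phi$ be an integer combination of blocks of a space $R$, such that all
coefficients of $\partial\Phi$ are at least $-1$. There are a multiset $\Psi$
and a packing $\cN$ of blocks of some space $R\oplus\F_q^N$ such that
$\partial\Phi=\partial\Psi-\partial\cN$ and $N,|\Psi|,|\cN|\le\Theta|\Phi|$.
The lines of $R$ covered by $\cN$ are those with coefficient $-1$ in
$\partial\Phi$.

If $R=P\oplus R'$ and all blocks of $\Phi$ are maps $P\to R'$, then all blocks
of $\Psi$ and $\cN$ can be taken to be maps $P\to R'\oplus\F_q^N$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi^+-\Phi^-$. We repeatedly enlarge the ambient space $V$,
starting from $R$, and modify the two multisets. At all times $\Phi^-$ covers
each line not contained in $R$ at most once.

Suppose that a line $e\subset R$ lies in $B\in\Phi^+$ and in $B'\in\Phi^-$.
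Adjoin to $V$ a summand $Y_1\oplus Y_2\oplus\F_q^2$ with $\dim Y_i=k$. Choose a
complement $B_1$ of $Y_1$ in $E_1=B\oplus Y_1$ with $B_1\cap B=e$, and a
complement $B_2$ of $Y_2$ in $E_2=B'\oplus Y_2$ with $B_2\cap B'=e$. The space
$E_3=(B_1+B_2)\oplus\F_q^2$ has dimension $2k$. Let $Y_3$ be a common complement
of $B_1$ and $B_2$ in $E_3$. In the setting of the last assertion, take for
$Y_3$ the kernel of the projection $E_3\to P$. Choose tilings $\cX_i,\cX_i'$ of
$(E_i,Y_i)$ with
$$
B\in\cX_1,\qquad B_1\in\cX_1'\cap\cX_3,\qquad B_2\in\cX_3'\cap\cX_2,\qquad
B'\in\cX_2'.
$$
Replace $B$ in $\Phi^+$ by $(\cX_1'-B_1)+(\cX_3'-B_2)+(\cX_2'-B')$, and replace
$B'$ in $\Phi^-$ by $(\cX_1-B)+(\cX_3-B_1)+(\cX_2-B_2)$. This does not change
$\partial\Phi$. We have
$$
E_1\cap V=B,\quad E_2\cap V=B',\quad E_1\cap E_2\subset V,\quad
E_3\cap(V+Y_i)=B_i\quad(i=1,2).
$$
Hence the new negative blocks form a packing, and the lines of $V$ which they
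cover are the lines of $B'$ other than $e$. The number of lines of $R$ covered
by $\Phi^-$, counted with multiplicity, has dropped by one. After at most
$r|\Phi|$ steps no line of $R$ is covered by both multisets, and we take
$\Psi=\Phi^+$ and $\cN=\Phi^-$.
\end{proof}

The next lemma changes the lines above one line of a block $P$, and leaves the
lines above all other lines of $P$ unchanged. Put $Q=q^{k(k-1)(k-2)}$.

\begin{lemma}
\label{lem:gate}
Let $\ell$ be a line of a block $P$, let $\dim Z=k(k-1)$, and let $Y=\F_Q$.
Suppose that $J:\Hom(\ell,Z)\to\{0,\pm1\}$ satisfies
$\sum_{j:\,j(x)=z}J(j)=0$ for all nonzero $x\in\ell$ and all $z\in Z$. Then
there is an integer combination $\Phi$ of maps $P\to Z\oplus Y$ with
$|\Phi|\le\Theta$ and
$$
\partial\Phi=\sum_j J(j)\sum_{j'\in\Hom(\ell,Y)}\{j+j'\}.
$$
\end{lemma}

\begin{proof}
Let $\Phi_0=\sum_{f:P\to Z}J(f|_\ell)\{f\}$. By the hypothesis on $J$, the lines
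above any $\ell'\ne\ell$ cancel in $\partial\Phi_0$. Since $|Z|^{k-2}=Q$, we
obtain $\partial\Phi_0=Q\sum_jJ(j)\{j\}$.

Fix an injection $\lambda:P\to Y$, and choose a uniformly random map
$\mu:P\to Y$ vanishing on $\ell$. The restrictions of $\lambda$ and $\mu$ to a
given line $\ell'\ne\ell$ are proportional over $\F_Q$ with probability $1/Q$.
Since $r<Q$, we can fix $\mu$ so that this happens for no such $\ell'$. For
$f:P\to Z$ put
$$
\Gamma(f)=\sum_{y,y'\in Y}
\bigl(\{f+y\lambda+y'\lambda^q\}-\{f+y\lambda+y'\mu\}\bigr).
$$
Above $\ell'\ne\ell$, both halves cover $f|_{\ell'}+\Hom(\ell',Y)$ once. Thus
$$
\partial\Gamma(f)=\sum_{j'\in\Hom(\ell,Y)}\{f|_\ell+j'\}
-Q\sum_{y\in Y}\{(f+y\lambda)|_\ell\}.
$$
Extend each $j$ to a map $f_j:P\to Z$. Take for $\Phi$ the sum of
$\sum_jJ(j)\Gamma(f_j)$ and the translates of $\Phi_0$ by the maps $y\lambda$.
\end{proof}

\section{Flexible Packings}
\label{sec:flex}

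\begin{lemma}
\label{lem:approx}
If $h\ge k$ and $u\ge4h^2$, then some packing of $\F_q^u$ covers all but a
fraction $q^{2-h}$ of the lines.
\end{lemma}

\begin{proof}
We construct spaces $V_i$ and families of subspaces of $V_i$, of dimensions
between $k$ and $h$, which partition the lines that project onto a line of
$V_0$. Start with $V_0=\F_q^h$ and the family $\{V_0\}$. Let
$V_{i+1}=V_i\oplus W$, where $\dim W=b\ge h$, and let $H$ be a member of
dimension $j$ of the current family.

If $j=k$, replace $H$ by the maps $H\to W=\F_{q^b}$ of Lemma~\ref{lem:mrd}. If
$j>k$, regard $W$ as a hyperplane of $\F_{q^{b+1}}$. Take the $q^{2b+2}$ maps
$H\to\F_{q^{b+1}}$ of Lemma~\ref{lem:mrd}, and intersect their graphs with
$H\oplus W$. These intersections partition the lines above the lines of $H$,
and have dimension $j$ or $j-1$. Reducing the maps modulo $W$ gives every
linear form on $H$ equally often. So $q^{2b+2-j}$ intersections have dimension
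$j$, and they cover a fraction $q^{2-j}\le q^{-2}$ of these lines.

Perform $3h$ rounds, choosing the values of $b$ so that $\dim V_{3h}=u$, and
keep the members of dimension $k$. If a line above a line of $V_0$ is left
uncovered, then the dimension failed to drop in at least $2h$ rounds. This
happens for a fraction at most $2^{3h}q^{-4h}\le q^{-h}$ of these lines. At most
a fraction $(q+1)q^{-h}$ of all lines do not project onto a line of $V_0$.
\end{proof}

For a block $Y_0$ and a subspace $D\supseteq Y_0$ of dimension at most $k+2$,
the set of lines $e$ with $e+Y_0=D$ is called a \emph{cell}. The cells with a
given $Y_0$ partition the lines of the space. The lines of a block form a cell.

\begin{theorem}
\label{thm:flex}
Let $w\ge k^3$ be a multiple of $k$, and let $m\ge300w^4$. There are a packing
$\cT$ of $\F_q^m$ and a randomized procedure which, given a block $B$, either
fails or returns a set $\cA(B)\subseteq\cT$ with $B\preceq\cA(B)$ and
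$|\cA(B)|\le\Theta$. They have the following properties.
\begin{enumerate}
\item[(a)] At most $\Theta q^{2m-2w}$ lines are not covered by $\cT$, and they
form a disjoint union of cells.
\item[(b)] If $B$ is uniformly random, the procedure fails with probability at
most $\Theta q^{-w}$. Any given member of $\cT$ is returned with probability at
most $\Theta q^{w-2m}$.
\item[(c)] If $B$ and $B'$ share no line and $\gamma\in\GL_m(q)$ is uniformly
random, then $\cA(\gamma B)$ and $\cA(\gamma B')$ are defined and intersect with
probability at most $\Theta q^{-w}$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The packing.} Choose $u\equiv m\pmod k$ with $16w^2\le u<16w^2+k$. Write
$$
\F_q^m=U\oplus W,\qquad W=W_0\oplus W_1\oplus Y,
$$
where $\dim U=u$, $\dim W_0=w$, $Y=\F_Q$, and $W_0,W_1,Y$ are vector spaces over
$K=\F_{q^k}$. Let $\cP$ be a packing of $U$ given by Lemma~\ref{lem:approx} with
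$h=2w$. The space $W_1$ has more than $|\GL(U)|$ one-dimensional $K$-subspaces
$p$. Assign elements $g_p\in\GL(U)$ to them as evenly as possible. Then every
block of $U$ belongs to $g_p\cP$ for at least a fraction
$|\cP|/(2|\cG_q(u,k)|)$ of all $p$. For a $K$-subspace $M$ of $W$, put
$\cP(M)=g_p\cP$ if $(M+Y)\cap W_1$ is a one-dimensional $K$-subspace $p$, and
put $\cP(M)=\cP$ otherwise.

For each block $P$ of $U$ fix a bijection $\pi_P:P\to K$. Call the maps
$(a,b)_P=a\pi_P+b\pi_P^q$ \emph{standard}, and define
$$
\cT=\{(a,b)_P:\ a,b\in W,\ P\in\cP(Ka+Kb)\}.
$$
By Lemma~\ref{lem:mrd}, $\cT$ is a packing. It covers a line $f:\ell\to W$ if
and only if $\cP(M)$ covers $\ell$, where $M$ is the $K$-span of $f(\ell)$. The
distribution of $M$ for uniformly random $f$ does not depend on $\ell$, so a
fraction at most $q^{2-2w}$ of these lines is uncovered. The lines which meet
$W$ form a fraction at most $(q+1)q^{-u}$ of all lines. Whether a line $e$ is
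covered depends only on $e+Y$. This proves (a), with any block $Y_0\subset Y$.

A tilde denotes extension of scalars to $K$. The maps $\pi_P^{q^j}$,
$0\le j<k$, give a basis of the dual of $\tilde P$. Let $\epsilon_j$ be the dual
basis, so that $f=\sum_j\tilde f(\epsilon_j)\pi_P^{q^j}$ for every $f:P\to W$.
The $K$-span $R_P$ of $\epsilon_2,\ldots,\epsilon_{k-1}$ is complementary to
$\tilde\ell$ for every line $\ell\subset P$. We have
\begin{equation}
\label{eq:recode}
f\preceq\bigl\{(\tilde f(v_0),\tilde f(v_1))_P:\
v_0\in\epsilon_0+R_P,\ v_1\in\epsilon_1+R_P\bigr\}.
\end{equation}
Indeed, these standard maps cover all lines in the sets
$f|_\ell+\Hom(\ell,\tilde f(R_P))$, and the same lines are partitioned by the
maps $f+(z,z')_P$ with $z,z'\in\tilde f(R_P)$.

\medskip
\emph{The procedure.} We fail unless $B$ is a map
$t=\sum_jt_j\pi_P^{q^j}:P\to W$, and each line $\ell\subset P$ lies in a block
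$P_\ell\in\cP$, with the $P_\ell$ distinct. For random $B$ this has failure
probability at most $\Theta q^{-2w}$. Given $P$, the $t_j$ are independent and
uniform in $W$. Choose $b$ uniformly among the nonzero vectors of $W_1$ with
$P\in\cP(Kb)$, and put $s=(t_0,b)_P$.

Let $Z$ be a $K$-space whose basis consists of indeterminates
$d_1,\ldots,d_{k-1}$, and put $d=\sum_{j\ge1}d_j\pi_P^{q^j}$. We shall
substitute $t_1-b$ for $d_1$, $t_j$ for $d_j$ if $j\ge2$, and independent
uniform vectors of $W$ for all further indeterminates. Thus $t=s+d$. The values
of $t_0$ and of all indeterminates are independent and uniform, even given $P$
and $b$. Put
$$
S=\{s+(z+y,y')_P:\ z\in Z,\ y,y'\in Y\},\qquad S'=S+d.
$$
Then $B\in S'$.

Fix a line $\ell\subset P$. Let $J$ be $1$ on the maps $z\pi_P|_\ell$ and $-1$
on the maps $(d+z\pi_P)|_\ell$, $z\in Z$, and let it be $0$ elsewhere. These two
sets of maps are disjoint. At any nonzero $x\in\ell$, each set takes every value
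in $Z$ once. Apply Lemma~\ref{lem:gate} to $J$ and $P_\ell$, and then
Lemma~\ref{lem:clean}, regarding the new basis vectors as indeterminates. We
obtain a packing $\cN_\ell$ which consists of maps defined on $P_\ell$.

Let $g$ be a map with kernel $\ell$ from $P_\ell$ onto the $\F_q$-span of $k-2$
new indeterminates. For each $f\in\cN_\ell$, let $\psi_f$ map $K$ onto the
$\F_q$-span of $k$ new indeterminates. With $\pi=\pi_{P_\ell}$, put
$$
\cM_\ell=\{f+g+\psi_f\circ(\alpha\pi+\beta\pi^q+\pi^{q^2}):\
f\in\cN_\ell,\ \alpha,\beta\in K\}.
$$
We make these choices depend only on $\ell$ and $\pi_P|_\ell$. Let
$\sigma_\ell$ be the standard map on $P_\ell$ which agrees with $s$ on $\ell$.
Translation by $\sigma_\ell+g$ turns the right side of the identity in
Lemma~\ref{lem:gate} into the part of $\partial S-\partial S'$ above $\ell$.
Below, $\sigma+\cN$ in parentheses denotes a translate. After substitution,
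using~(\ref{eq:split}), we get
$$
B\preceq S'\preceq S+\sum_\ell(\sigma_\ell+g+\cN_\ell)
\preceq S+\sum_\ell(\sigma_\ell+\cM_\ell).
$$
Apply~(\ref{eq:recode}) to each block in the last sum, and keep $S$. The result
is a multiset $\cA$ of at most $\Theta$ standard maps with $B\preceq\cA$. We
return $\cA$ if $t_0,\ldots,t_{k-1}$ are $K$-independent modulo $W_1+Y$ and $\cA$
consists of distinct members of $\cT$. Otherwise we fail.

\medskip
\emph{The probability of failure.} The condition on the $t_j$ fails with
probability at most $\Theta q^{-w}$. If it holds, the members of $S$ are
distinct and belong to $\cT$, since their packing $\cP(M)$ is $\cP(Kb)$. The
blocks $P$ and $P_\ell$ are distinct, so it remains to consider the standard
maps on one $P_\ell$.

Extend scalars to $K$ in the span of the indeterminates. We first show that the
pairs $(\tilde h(v_0),\tilde h(v_1))$, where $h\in\cM_\ell$ and
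$v_i\in\epsilon_i+R_{P_\ell}$, are formally distinct. Suppose that $h,v_0,v_1$
and $h',v_0',v_1'$ give the same pair. The indeterminates of $g$ show that
$v_i=v_i'$. So $\tilde h-\tilde h'$ vanishes on a two-dimensional $K$-space.
Suppose $h\ne h'$. If they come from the same $f$, then $\tilde h-\tilde h'$ has
a kernel of dimension at most one, a contradiction. If they come from
$f\ne f'$, then the indeterminates of $\psi_f$ and $\psi_{f'}$ force this
$K$-space to be $\tilde\ell'$ for a line $\ell'$ on which $f=f'$. This is
impossible, since $\cN_\ell$ is a packing. Formally distinct pairs coincide after
substitution with probability at most $1/|W|$, and adding the standard map
$\sigma_\ell$ does not affect coincidences.

Next, reduce $\sigma_\ell+h$ modulo $W_1+Y$, and treat $t_0$ as another
indeterminate. We claim that the $K$-linear extension of this formal map is
injective. The coefficients of the indeterminates other than $t_0$ and the $d_j$
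are $\F_q$-linear forms on $P_\ell$. Their common kernel $D$ lies in $\ell$,
because of $g$. On $\ell$, the coefficient of $t_0$ is $\pi_P$, and this proves
the claim if $\dim D\le1$. If $D=\ell$, then $h|_\ell$ is a line covered by
$\cN_\ell$ inside $P_\ell\oplus Z\oplus Y$. By Lemma~\ref{lem:clean} it equals
$(d+z\pi_P)|_\ell$ modulo $Y$, for some $z$. The coefficients of $t_0$ and $d_1$
are then $\pi_P$ and $\pi_P^q+z_1\pi_P$ with $z_1\in K$, which are independent
on $\tilde\ell$. The claim follows.

Consequently, the two coefficients of each of our standard maps on $P_\ell$ are
independent $K$-linear forms in independent uniform vectors of $W_0$. Except
with probability $\Theta q^{-w}$, all these pairs are $K$-independent modulo
$W_1+Y$. Their packing $\cP(M)$ is then $\cP$, so the maps belong to $\cT$.

\medskip
\emph{The remaining estimates.} The map $s$ takes any given value with
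probability at most
$$
\frac1{|\cG_q(u,k)|}\cdot\frac1{|W|}\cdot
\frac{2|\cG_q(u,k)|}{|\cP|(|W_1|-1)}\le\Theta q^{w-2m}.
$$
On success $s\in\cT$, so each of its lines determines it. A given member of
$\cT$ can be returned in at most $\Theta$ roles. A role is a position in $S$, or
a choice of $\ell$, of $\pi_P|_\ell$, and of one formal pair. The role and the
values of the indeterminates determine $s$ or $s|_\ell$, and these values are
independent of $s$. This completes the proof of (b).

In (c), the two sets can intersect only if one block of $\cP$ contains the
projections to $U$ of a line $\gamma e\subset\gamma B$ and of a line
$\gamma e'\subset\gamma B'$, both projections being lines. The line $\gamma e$
determines this block. As $e'\ne e$, the line $\gamma e'$ contains a vector
which is uniform outside $\gamma e$. The probability is therefore at most
$2r^2q^{k-u}$.
\end{proof}

\section{Orbits of the Cyclic Shifts}
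\label{sec:orbits}

Let $n\ge k+2$ be admissible, $F=\F_{q^n}$, and $T=F^*/\F_q^*$. The points of
$F$ are the elements of $T$. From now on, lines of $F$ are counted modulo $T$: a
combination of lines stands for its image in the free module on the orbits, and
$\bd$ is $\partial$ followed by this reduction. The relation $\preceq$ is
understood with $\bd$ in place of $\partial$.

Every orbit of lines has size $|T|$, except for the orbit of $\F_{q^2}$ when $n$
is even. In that case $k$ is even and divides $n$. Two lines lie in the same
orbit if and only if they have bases with $x_1/x_2=x_1'/x_2'$. Thus an orbit
corresponds to fewer than $q^3$ ratios.

\begin{lemma}
\label{lem:diff}
There is a power $q^a\le\Theta$ such that, for any two lines $e,e'$ of $F$, we
have $q^a(e-e')=\bd\Phi$ for some $\Phi$ with $|\Phi|\le\Theta$.
\end{lemma}

\begin{proof}
Write $X\approx X'$ if $q^a(X-X')=\bd\Phi$ with $q^a,|\Phi|\le\Theta$. We may
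add up to $\Theta$ such relations, and cancel factors $q$. Let $\cL(E)$ be the
sum of the lines of a subspace $E$, and let $\cL(E,x)$ be the sum of those
through the point $x$.

Let $e\subset E$ with $\dim E=k+2$. The complements of $e$ in $E$ cover each
line disjoint from $e$ exactly $q^{2(k-2)}$ times. The sum of these lines is
$\cL(E)-\sum_{x\in e}\cL(E,x)+qe$. Hence
\begin{equation}
\label{eq:points}
qe\approx\sum_{x\in e}\cL(E,x)-\cL(E).
\end{equation}
Put $\delta_D(x,y)=\cL(D,x)-\cL(D,y)$. Suppose $x,y\in D\subseteq E$ and
$\dim D=j\ge3$. Sum~(\ref{eq:points}) over the lines of $D$ through $x$, and
subtract the corresponding sum for $y$. This gives
\begin{equation}
\label{eq:delta}
\delta_D(x,y)\approx[j-2]\,\delta_E(x,y).
\end{equation}
For $x\ne y$, any two three-dimensional spaces containing $x$ and $y$ lie in a
common $E$. By the case $j=3$, the class of $\delta_E(x,y)$ does not depend on
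$E$. It is invariant under shifts, and it is additive along any three points.
Therefore $\delta_E(x,y)\approx\chi(x/y)$, where
$\chi(gg')\approx\chi(g)+\chi(g')$ for $g,g'\in T$.

Any two lines lie in a common $E$, so~(\ref{eq:points}) gives
$$
q(e-e')\approx\chi\Bigl(\prod_{x\in e}x\Big/\prod_{x\in e'}x\Bigr).
$$
Taking $e=ge'$, we find $0\approx\chi(g^{q+1})\approx(q+1)\chi(g)$. If $n$ is
odd, every element of $T$ is a $(q+1)$-st power, so $\chi\approx0$. If $n$ is
even, then $k$ is even. Now~(\ref{eq:delta}) with $D=E$ gives
$[k-1]\chi\approx0$, and $[k-1]$ is prime to $q+1$. Again $\chi\approx0$.
\end{proof}

Call a rational combination of orbits \emph{$\nu$-cellular} if it is a
combination of at most $\nu$ cells whose coefficients have denominators prime
to $q$.

\begin{lemma}
\label{lem:signed}
If a set $J$ of orbits is $\nu$-cellular and $r$ divides $|J|$, then
$J=\bd\Phi$ for an integer combination $\Phi$ of blocks with
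$|\Phi|\le\Theta\nu$.
\end{lemma}

\begin{proof}
By M\"obius inversion, a cell is an integer combination of the $\cL(D')$ with
$Y_0\subseteq D'\subseteq D$. The blocks of $D'$ cover each of its lines $1$,
$[k-1]$, or $r$ times. So $[k-1]r$ times any cell has the form $\bd\Phi$ with
$|\Phi|\le\Theta$. The factor $[k-1]r$ is prime to $q$. Reducing coefficients
modulo the power $q^a$ of Lemma~\ref{lem:diff}, we can therefore write
$J=\bd\Phi_1+q^aJ'$ with $\Phi_1$ and $J'$ integral and
$|\Phi_1|,|J'|\le\Theta\nu$. The sum of the coefficients of $J'$ is divisible by
$r$. After subtracting a multiple of the lines of one block, $J'$ becomes a sum
of at most $\Theta\nu$ differences of lines. Now apply Lemma~\ref{lem:diff}.
\end{proof}

Assume from now on that $F$ has a subfield $L=\F_{q^m}$ with $k+2\le m\le n/3$.
An \emph{$L$-plane} is a two-dimensional $L$-subspace of $F$. It is
\emph{regular} if its stabilizer in $F^*$ is $L^*$. The only other $L$-planes
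are the shifts of $\F_{q^{2m}}$, which occur when $n/m$ is even, and then
$n\ge4m$.

Identify one $L$-plane $M$ from each orbit with $L^2$, and transport these
coordinates to the other members of the orbit by fixed shifts. In $M$, put
$$
M_\infty=0\oplus L,\qquad H_{a,b}=\{(x,ax+bx^q):x\in L\}\quad(a,b\in L).
$$
By Lemma~\ref{lem:mrd}, the spaces $H_{a,b}$ partition the lines of $M$ which
meet $M_\infty$ trivially. Such a line spans $M$ over $L$ exactly when $b\ne0$.
Since $\lambda H_{a,b}=H_{a,b\lambda^{1-q}}$, the group $L^*/\F_q^*$ permutes the
spaces with $b\ne0$ freely.

Let $\cH$ contain one space from each $T$-orbit of spaces $H_{a,b}$ with $b\ne0$
and $M$ regular. The lines in the members of $\cH$ lie in pairwise distinct
orbits, all of size $|T|$. The number of orbits of regular $L$-planes is within
a constant factor of $q^{n-3m}$, and each contributes $(q-1)q^m$ members to
$\cH$. Hence
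$$
q^{n-2m}/\Theta\le|\cH|\le\Theta q^{n-2m}.
$$
For a $T$-invariant set $X$ of lines, put
$\langle X\rangle=|T|^{-1}\sum_{e\in X}e$. An orbit of size $|T|$ contained in
$X$ has coefficient one in $\langle X\rangle$.

\begin{lemma}
\label{lem:rest}
Let $X$ be the set of lines which lie in no shift of a member of $\cH$. Then
$\langle X\rangle$ is $\Theta q^{n-m}$-cellular.
\end{lemma}

\begin{proof}
The lines in shifts of $L$ contribute $\cL(L)/[m]$, which involves at most
$q^{2m}$ cells. Every other line spans a unique $L$-plane $M$. Those which meet
$M_\infty$ are represented, modulo $L^*$, by the lines of $\F_q\oplus L$ not
contained in $M_\infty$. These form at most $q^{2m}$ cells, with
$Y_0\subset M_\infty$. This accounts for the regular $L$-planes. In the
exceptional $L$-plane we also take the lines of one space $H_{a,b}$, $b\ne0$,
from each $L^*$-orbit. This gives at most $\Theta q^{3m}\le\Theta q^{n-m}$ cells,
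each with coefficient $1/(q^m+1)$.
\end{proof}

\section{Cyclic Steiner Structures $\dS_q[2,k,n]$}
\label{sec:cyclic}

Let $\Theta_0\ge q^{2k}$ be a fixed value of $\Theta$ which bounds $N$, $|\Psi|$,
and $|\cN|$ in Lemma~\ref{lem:clean} whenever $|\Phi|\le r+1$. A \emph{free
packing} is a packing $\cN$ of $F\oplus\F_q^N$ which covers no line of $F$, and
has $N,|\cN|\le\Theta_0$. A \emph{substitution} is a map
$\varphi:F\oplus\F_q^N\to F$ which is the identity on $F$.

We now fix $w=k^c$, with an absolute constant $c\ge3$ so large that
$q^{w/2}\ge8\Theta$ for each of the finitely many values of $\Theta$ in this
paper. This is possible because none of them depends on $w$, $m$, or $n$. We
assume that $m\ge300w^4$.

A random element of a finite set $\Omega$, possibly undefined on some outcomes,
is called \emph{flat} if it takes each value with probability at most
$\Theta/|\Omega|$.

\begin{lemma}
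\label{lem:cascade}
For every free packing $\cN$ there is a random experiment which starts with a
uniformly random substitution $\varphi$, and fails with probability at most
$\Theta q^{-m}$. On success, it produces blocks $B_1,\ldots,B_j$, $j\le\Theta$,
which lie in members of $\cH$, pairwise share no line, and satisfy
$\varphi(\cN)\preceq\{B_1,\ldots,B_j\}$. Each $B_i$ is flat among all blocks
contained in members of $\cH$.
\end{lemma}

\begin{proof}
Each block of $\cN$ meets $F$ in at most a point. Except with probability
$\Theta q^{-n}$, all their images under $\varphi$ are blocks. After an
independent random shift, each image is flat among all blocks of $F$.

A vector of $F\oplus\F_q^N$ is a polynomial of degree at most one in the $N$
substituted values, whose linear part has coefficients in $\F_q$. Let $v_1,v_2$
and $v_1',v_2'$ be bases of two distinct lines covered by $\cN$. Neither line
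lies in $F$, so each basis consists of coprime polynomials. An identity
$v_1v_2'=v_2v_1'$ would give $v_i'=\mu v_i$ with $\mu\in F$, and the linear parts
would force $\mu\in\F_q$. So there is no such identity. By the Schwartz--Zippel
bound, the lines of $\varphi(\cN)$ lie in distinct orbits except with
probability $\Theta q^{-n}$.

\medskip
\emph{A trade.} Let $G=\F_q^{2k-2}$. In $\bigwedge^{k-1}G$ consider the
\emph{stars} $A\wedge G$, where $A\subset G$ has dimension $k-2$, and the
\emph{tops} $\bigwedge^{k-1}C$, where $C\subset G$ has dimension $k$. Here a
subspace in a wedge product stands for the product of one of its bases. Stars
and tops are blocks. Both families partition the same set of lines, namely the
lines $e(A,C)$ with $A\subset C$, whose points are the $(k-1)$-dimensional spaces
between $A$ and $C$. Fix one top, belonging to $C_0$, and an ordered basis of it.

Call a map $\iota:G\to L^k$ \emph{generic} if it sends any $k$ independent
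vectors to $L$-independent vectors. It induces a map from $\bigwedge^{k-1}G$ to
$\Lambda=\bigwedge_L^{k-1}L^k$. The image of a basis of a top is an $L$-basis of
$\Lambda$. The image of the star of $A$ spans the two-dimensional $L$-space
$\iota(A)\wedge L^k$, and any two independent vectors of the star have
$L$-independent images. Different stars span different $L$-spaces. Hence
\begin{equation}
\label{eq:prop}
\text{no two lines $e(A,C)$ have images which differ by a factor from $L^*$.}
\end{equation}
Let $\theta:\Lambda\to F$ be $L$-linear, and suppose that $\theta\iota$ is
injective on all stars and tops. If it maps the fixed top onto $B$, then
$B\preceq\{\text{images of the stars}\}$. We make this replacement in two
rounds. In each round it is applied to all current blocks, with independent
random choices.

\medskip
\emph{First round.} Given $B$, choose a random ordered basis of $B$ and a
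uniformly random generic $\iota$. Let $\theta$ be the $L$-linear map which
matches the two ordered bases. A uniformly random map $G\to L^k$ is generic
with probability at least $1/2$. So, as $B$ is flat, $(\iota,\theta)$ is flat
among all pairs of maps.

For a uniformly random pair, condition on $\iota|_A$, assumed of $L$-rank $k-2$,
and on $\theta$. The $k$ basis vectors of the star of $A$ are then independent
and uniform in $M=\theta(\iota(A)\wedge L^k)$. The space $M$ is spanned by two
independent uniform elements of $F$. Thus, except with probability
$\Theta q^{-m}$, the map $\theta\iota$ is injective on all stars and tops, and the
image of each star lies in a regular $L$-plane $M$ and meets $M_\infty$
trivially. Each such image, together with its $M$, is flat among all pairs of
this kind.

\medskip
\emph{Second round.} Let $B\subset M=L^2$ be one of these blocks. For an
injection $\kappa:G\to L$, the map
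$\iota=(\kappa,\kappa^q,\ldots,\kappa^{q^{k-1}})$ is generic. Let
$\Delta:\Lambda\to L$ be the minor on the first $k-1$ coordinates. It gives the
Moore determinant of $k-1$ values of $\kappa$, and hence it is injective on each
star and top. On the image of $\bigwedge^{k-1}G$, the function $\Delta^q$ agrees
with the minor on the last $k-1$ coordinates. Put $\theta=(\lambda\Delta,y)$,
where $\lambda\in L^*$ and $y$ is an $L$-linear form on $\Lambda$.

If $(\kappa,\lambda,y)$ is uniformly random, then the basis of the fixed top is
mapped to a uniformly random ordered basis of a block which meets $M_\infty$
trivially. This is clear for the second coordinates. For the first coordinates
$x_1,\ldots,x_k$, take the basis of the top formed by the cofactors of a basis
of $C_0$, and let $c_1,\ldots,c_k$ be the values of $\kappa$ on the latter. Then
$x$ is a uniformly random nonzero solution of
$$
\sum_ix_ic_i^{q^j}=0\quad(0\le j\le k-2),\qquad\text{that is, of}\qquad
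\sum_ic_ix_i^{q^{-j}}=0\quad(0\le j\le k-2).
$$
By the symmetry of these equations, each $\F_q$-independent $x$ corresponds to
exactly $q^m-1$ tuples $c$, all of them $\F_q$-independent. So $x$ is uniform.

Given $B$ and a random ordered basis of it, we choose $(\kappa,\lambda,y)$
uniformly among the triples which produce this basis. The triple is then flat.
On the $L$-span of a star, the two minors above are $L$-independent. So for
uniform $y$ the star is mapped into $H_{a,b}$, where $(a,b)$ is uniform in $L^2$.
Given $\lambda$ and $\kappa|_A$, each first coordinate in a basis of the star is
the value, at a further value of $\kappa$, of one $\F_q$-linear map with a kernel
of size $q^{k-2}$. These $k$ coordinates are therefore flat in $L^k$. Except
with probability $\Theta q^{-m}$ we always have $b\ne0$. Shifting the resulting
blocks into members of $\cH$ gives flat blocks $B_1,\ldots,B_j$.

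\medskip
\emph{Distinct orbits.} It remains to show that each round keeps the lines in
distinct orbits, except with probability $\Theta q^{-m}$.

First take two lines of the same trade, and bases $v_1,v_2$ and $v_1',v_2'$ of
their images in $\Lambda$. In the first round,
$\theta(v_1)\theta(v_2')-\theta(v_2)\theta(v_1')$ is a quadratic polynomial in
the $k$ values which define $\theta$. It is nonzero by~(\ref{eq:prop}), so it
vanishes with probability at most $\Theta q^{-n}$. In the second round, a shift
taking one basis to the other is some $\mu\in L^*$, since $M$ is regular. It is
determined by the first coordinates, and we need $y(v_i'-\mu v_i)=0$ for
$i=1,2$. By~(\ref{eq:prop}) this has probability at most $\Theta q^{-m}$.

Different trades are independent given the current blocks, and the lines of
these blocks are already in distinct orbits. So it suffices to show the
following: given $B$, the image of a line $e(A,C)$ with $C\ne C_0$ falls into any
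prescribed orbit, without an earlier failure, with probability at most
$\Theta q^{-m}$. Choose a hyperplane $G_0\supseteq C_0$ of $G$ and a vector
$u\in C\setminus G_0$. Put $X_0=C\cap G_0$. Choose two points $X,X'$ of $e(A,C)$,
taking $X=X_0$ if $A\subset X_0$. Then $X'\ne X_0$, and there is a vector
$v\in(X\cap X_0)\setminus X'$.

In the first round, condition on $\iota|_{G_0}$, which determines $\theta$.
Adding $\tau\iota(v)$ to $\iota(u)$, where $\tau\in L$, fixes the image of $X$.
It changes the image of $X'$ by $\tau$ times a nonzero $\F_q$-multiple of the
image of $X_0$. In the absence of failure these images of $X$ and $X_0$ are
nonzero. So at most one $\tau$ gives a prescribed ratio.

In the second round, condition on $\lambda$, $y$, and $\kappa|_{G_0}$. Then
$z=\kappa(u)$ is uniform outside $\kappa(G_0)$. Up to a factor in $\F_q^*$, the
Moore determinant of $\kappa(X)$ is the product of one nonzero vector from each
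point of $\kappa(X)$. As a polynomial in $z$, its roots are the elements
$-\kappa(g)$ with $g\in G_0$ and $u+g\in X$. This set differs from the
corresponding set for $X'$. Hence the ratio of the first coordinates of the
images of $X$ and $X'$ is a nonconstant rational function of $z$, of degree at
most $q^{k-2}$. Since $M$ is regular, a prescribed orbit allows fewer than $q^3$
values of this ratio. The bound follows in both rounds.
\end{proof}

Let $\cT$ be the packing of Theorem~\ref{thm:flex}. Given isomorphisms
$\gamma_H:\F_q^m\to H$ for $H\in\cH$, the \emph{template} is
$\cT^*=\bigcup_H\gamma_H\cT$. Its lines lie in distinct orbits.

\begin{lemma}
\label{lem:absorb}
The maps $\gamma_H$ can be chosen so that the following holds. Let $\cN$ be any
free packing, let $\Psi$ be a multiset of at most $\Theta_0$ blocks of the same
space, and let $\cZ\subset\cT^*$ satisfy $|\cZ|\le q^{n-3w/2}$. Then there are a
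substitution $\varphi$, injective on each block of $\cN$ and $\Psi$, and a set
$\cA\subseteq\cT^*\setminus\cZ$, such that $\varphi(\cN)\preceq\cA$ and
$|\cA|\le\Theta$.
\end{lemma}

\begin{proof}
Fix $\cN$. Run the experiment of Lemma~\ref{lem:cascade}, which does not involve
the $\gamma_H$. On success, apply the procedure of Theorem~\ref{thm:flex} to each
$B_i$ in its space $H$, using $\gamma_H$. Let $p_H$ be the probability that, in
$H$, some application fails or two returned sets intersect. It depends only on
$\gamma_H$, and $p_H\le\Theta/|\cH|$ because the $B_i$ are flat.

Choose the $\gamma_H$ independently and uniformly. By parts (b) and (c) of
Theorem~\ref{thm:flex}, the expectation of $\sum_Hp_H$ is at most
$\Theta q^{-w}\le1/8$. By Hoeffding's inequality, the sum exceeds $1/4$ with
probability at most $\exp(-|\cH|/\Theta)$. There are at most $q^{\Theta n}$ free
packings, whereas $|\cH|\ge q^{n/3}/\Theta$. So we can fix the $\gamma_H$ with
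$\sum_Hp_H\le1/4$ for all $\cN$ simultaneously.

Now let $\cN,\Psi,\cZ$ be given. By flatness and Theorem~\ref{thm:flex}(b), a
given block of $\cT^*$ is returned with probability at most
$\Theta q^{w-2m}/|\cH|\le\Theta q^{w-n}$. So a member of $\cZ$ is returned with
probability at most $\Theta q^{-w/2}\le1/8$. The probability that the experiment
fails, or that $\varphi$ is not injective on a block of $\Psi$, is at most
$\Theta q^{-m}\le1/8$. Hence some outcome avoids all these events. Let $\cA$ be
the union of the returned sets.
\end{proof}

\begin{theorem}
\label{thm:main}
There is an absolute constant $c_0$ with the following property. Let $q$ be a
prime power, let $k\ge3$, and let $n\ge k^{c_0}$ be composite. Then a cyclic
Steiner structure $\dS_q[2,k,n]$ exists if and only if $n\equiv1$ or
$k\pmod{k(k-1)}$.
\end{theorem}

\begin{proof}
We recall why the condition is necessary~\cite{BNW}. Counting the blocks through
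a point gives $[k-1]\mid[n-1]$, and so $k-1$ divides $n-1$. Counting all blocks
shows that $[k]$ divides $[n][n-1]$, and hence $[\gcd(k,n)]\,[\gcd(k,n-1)]$. If
both greatest common divisors were proper divisors of $k$, this product would be
smaller than $[k]$. So $k$ divides $n$ or $n-1$.

Conversely, let $n$ be admissible. If $n$ is odd, let $m$ be its largest proper
divisor. If $n$ is even, then $k\ge4$ divides $n$, and we take $m=n/k$. For
suitable $c_0$ we have $300w^4\le\sqrt n\le m\le n/3$ in both cases. Fix a
template $\cT^*$ as in Lemma~\ref{lem:absorb}.

If $k\mid n$, let $\dS_0$ be the set of shifts of $\F_{q^k}$. Otherwise let
$\dS_0$ be empty. Let $X$ be the set of lines not covered by $\dS_0$. All orbits
in $X$ have size $|T|$. Their number is $q^{k-1}[n-k]/[2]$ in the first case and
$[n-1]/[2]$ in the second, and so it is divisible by $r$. Let $\cZ_0$ consist of
the blocks of $\cT^*$ which contain a line outside $X$. There are at most $r$ of
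them. Put
$$
J=\langle X\rangle-\bd(\cT^*-\cZ_0).
$$
This is a set of orbits, and $r$ divides $|J|$. The lines of $\dS_0$ contribute
$\cL(\F_{q^k})/[k]$, a multiple of one cell. By Lemma~\ref{lem:rest} and
Theorem~\ref{thm:flex}(a), $J$ is therefore $\Theta q^{n-2w}$-cellular. By
Lemma~\ref{lem:signed},
$$
J=\bd\Phi^+-\bd\Phi^-
$$
for multisets $\Phi^\pm$ with $|\Phi^+|+|\Phi^-|\le\Theta q^{n-2w}$.

We apply Lemma~\ref{lem:absorb} once for each block of $\Phi^+$, and then once
for each block of $\Phi^-$. Each time, $\cZ$ consists of $\cZ_0$ and all the sets
$\cA$ obtained earlier. Its size never exceeds
$\Theta q^{n-2w}\le q^{n-3w/2}$.

For $B\in\Phi^+$, consider the two tilings~(\ref{eq:split}) in
$B\oplus\F_q^k$. Let $\cN_B$ be the first with $B$ removed, and let $\Psi_B$ be
the second. Then $\cN_B$ is a free packing, and
$\partial B+\partial\cN_B=\partial\Psi_B$. Apply the lemma to $\cN_B$ and
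$\Psi_B$. The multiset $\varphi(\Psi_B)$ has, for each line $e\subset B$, a
separate member $B_e$ which contains $e$.

Since $J\ge0$, we can assign to the pairs $(B',e')$, where
$e'\subset B'\in\Phi^-$, distinct pairs $(B,e)$, where $e\subset B\in\Phi^+$,
with $e$ in the orbit of $e'$. Here repeated blocks are regarded as distinct.
For $B'\in\Phi^-$, shift each of its $r$ assigned blocks $B_e$ so that it
contains the corresponding line $e'$. Let $\Phi_{B'}$ be the sum of these $r$
blocks, minus $B'$. Every line has a nonnegative coefficient in
$\partial\Phi_{B'}$. Lemma~\ref{lem:clean} therefore gives a free packing
$\cN_{B'}$ and a multiset $\Psi_{B'}$ with
$\partial\Phi_{B'}+\partial\cN_{B'}=\partial\Psi_{B'}$. Apply
Lemma~\ref{lem:absorb} to them.

Adding all these identities, we find that $J$, together with the lines of all
the substituted free packings, equals $\bd$ of a multiset of blocks. Let
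$\cA^*\subseteq\cT^*\setminus\cZ_0$ be the disjoint union of all the sets $\cA$.
By the definition of $\preceq$, we have $J+\bd\cA^*=\bd\Psi^*$ for a multiset
$\Psi^*$. Hence
$$
\cB=\Psi^*+(\cT^*-\cZ_0-\cA^*)
$$
is a multiset of blocks with $\bd\cB=\langle X\rangle$. Its blocks contain one
line from each orbit in $X$, and no other lines. As these orbits have size
$|T|$, the shifts of the blocks of $\cB$ cover every line of $X$ exactly once.
Together with $\dS_0$, they form a cyclic $\dS_q[2,k,n]$.
\end{proof}

\section{What Happens in Prime Dimensions?}
\label{sec:prime}

One would like to delete the word ``composite'' from Theorem~\ref{thm:main}, and
we have not been able to do so. The subfield $L$ supplies the family $\cH$,
whose shifts cover almost all lines exactly once, and the trades of
Lemma~\ref{lem:cascade}. For a fixed prime $n$ and growing $q$, we do not even
know a cyclic packing which covers a fraction $1-o(1)$ of the lines.

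Our structures also need not be invariant under the Frobenius map. In
particular, the conjecture of~\cite{EtVa12}, that an $\dS_2[2,3,n]$ with both
kinds of symmetry exists for every prime $n\equiv1\pmod6$ with $n\ge13$, is not
settled here.

\section{Related Designs and Codes}
\label{sec:related}

Let $k$ and $n$ be as in Theorem~\ref{thm:main}, with $n$ admissible. The group
$T$ is cyclic of order $[n]$, and every pair of points lies in one block. The
blocks of $\cB$ therefore give the following.

\begin{cor}
For every prime power $q$ there is a difference family of index one in
$\Z_{[n]}$ whose blocks are $k$-dimensional subspaces of $\F_{q^n}$. It is an
ordinary $([n],[k],1)$ difference family if $k\nmid n$. It is relative to the
subgroup of order $[k]$ if $k\mid n$.
\end{cor}

A Steiner structure is also a code which meets the packing bound. Thus, for
every $q$, the largest size of a code in $\cG_q(n,k)$ with minimum subspace
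distance $2k-2$ is $[n][n-1]/([k][k-1])$, and a cyclic code attains it.

For $q=2$, the cosets of the blocks form a Steiner system
$S(3,2^k,2^n)$~\cite{EtVa11}. Since our structures are cyclic, this system is
invariant under the doubly transitive group of maps $x\mapsto ax+b$ of
$\F_{2^n}$.

\section{Conclusion and Open Problems}
\label{sec:conclude}

In composite dimensions beyond a fixed power of $k$, the divisibility conditions
are the only obstruction to a cyclic $\dS_q[2,k,n]$, whatever the field. The
main remaining question is whether a bound independent of $q$ also holds in
prime dimensions. It would be of interest to extend Theorem~\ref{thm:main} to
$t\ge3$, and to find the smallest dimension in which a nontrivial cyclic
$\dS_q[2,3,n]$ exists for every $q$.

\end{document}
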